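\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\lcm}{\operatorname{lcm}}

\title{Superexponentially many graphs are determined by their spectrum}
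\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conjecture of van Dam and Haemers predicts that almost every graph can be identified, up to isomorphism, from the eigenvalues of its adjacency matrix. The best known lower bound on the number of $n$-vertex graphs with this property, due to Koval and Kwan, has the form $e^{cn}$.

We improve this bound to $2^{n^2/4-O(n\log n)}$, which is roughly the square root of the number of all $n$-vertex graphs. In fact, we show that almost every balanced bipartite graph becomes determined by its spectrum once a triangle is tied to it by a path of length $15$.
\end{abstract}

\maketitle

\section{Introduction}

How much of an object can be recovered from its eigenvalues? For planar domains this is Kac's problem of hearing the shape of a drum~\cite{Kac66}. For graphs the question goes back to G\"unthard and Primas~\cite{GP56}, and it has been known since the work of Collatz and Sinogowitz~\cite{CS57} that eigenvalues do not always suffice. They fail to identify almost every tree~\cite{Sch73}, and the switching operation of Godsil and McKay~\cite{GM82} produces a great many further examples. These constructions rely on features that a typical graph does not have, and van Dam and Haemers~\cite{vDH03,Hae16} proposed that failure is the exception.

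\begin{definition}
Write $\chi_G$ for the characteristic polynomial of the adjacency matrix of a graph $G$. Two graphs $G,G'$ are \emph{cospectral} if $\chi_G=\chi_{G'}$. We say that $G$ is \emph{determined by its spectrum}, or \emph{DS}, if every graph cospectral with $G$ is isomorphic to $G$.
\end{definition}

\begin{conjecture}\label{conj}
All but a $o(1)$-fraction of the $(1+o(1))2^{\binom n2}/n!$ unlabelled $n$-vertex graphs are DS.
\end{conjecture}

The known lower bounds are very far from this. For two decades they had the form $e^{c\sqrt n}$, as one gets from disjoint unions of cliques~\cite{vDH03}. Koval and Kwan~\cite{KK24} then obtained $e^{cn}$, using an explicit family built from line graphs of unicyclic graphs, and they suggested that non-constructive methods would be needed to go much further. To our knowledge their bound is still the record (see the discussions in \cite{LVW26,Xia26}).

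Much more is known when the spectrum of the complement is also given. Wang and Xu~\cite{WX06} and Wang~\cite{Wan17} found arithmetic criteria for a graph to be determined by this \emph{generalised spectrum}, and Xiang~\cite{Xia26} recently proved that almost all graphs are determined by it. This does not by itself yield any DS graphs, because cospectral graphs need not have cospectral complements.

Our main result is the first lower bound whose logarithm has the conjectured order of magnitude.

\begin{theorem}\label{thm:main}
For all sufficiently large $n$, the number of unlabelled $n$-vertex graphs determined by their spectrum is at least
\[
\frac{2^{n^2/4-8n}}{n!}=2^{n^2/4-O(n\log n)}.
\]
\end{theorem}

The graphs we use are typical bipartite graphs, with a bounded number of extra vertices.

\begin{definition}
Let $H$ be a graph with a distinguished vertex $r$ (the \emph{root}). The graph $L_\ell(H,r)$ is obtained by adding $\ell+2$ new vertices $a,b,v_0,\dots,v_{\ell-1}$, a triangle $abv_0$, and a path $v_0v_1\dots v_\ell$ ending at $v_\ell=r$. The triangle and the path together form the \emph{lollipop}.
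\end{definition}

\begin{theorem}\label{thm:random}
Fix $\ell\ge15$. Let $H$ be a uniformly random bipartite graph with parts of sizes $m$ and $m+1$, and let $r$ be a fixed vertex in the larger part. Then $L_\ell(H,r)$ is DS with probability tending to $1$ as $m\to\infty$.
\end{theorem}

The idea is that half of the coefficients of the characteristic polynomial of a bipartite graph are zero, so there is room to store a second polynomial. The triangle makes use of this room: it causes the single spectrum of $L_\ell(H,r)$ to record the spectra of both $H$ and $H-r$. With two spectra in hand, the arithmetic methods developed for the generalised spectrum become available. We give a fuller outline in Section~\ref{sec:overview}.

\subsection{Further directions}
Theorem~\ref{thm:main} falls short of Conjecture~\ref{conj}: the leading term in the exponent is $n^2/4$, and it should be $n^2/2$. The following problems seem natural.
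\begin{itemize}
\item Can the constant $1/4$ be increased? Our method cannot do this, since there are only $2^{n^2/4+O(n)}$ bipartite graphs on $n$ vertices. The constant also appears in a weaker problem. A generalised spectrum is a pair of spectra, so Xiang's theorem implies that $n$-vertex graphs have at least $2^{n^2/4-O(n\log n)}$ different spectra. We do not know a better constant even there.
\item\medskip Can the lollipop be removed? That is, are almost all bipartite graphs DS? Here, as in Conjecture~\ref{conj}, the difficulty is that the orthogonal matrix relating two cospectral graphs need not be rational.
\item\medskip Are there $e^{cn^2}$ graphs determined by their Laplacian spectrum, or by their signless Laplacian spectrum? Exponential bounds for both can be found in \cite{KK24}.
\end{itemize}

\section{Proof overview}\label{sec:overview}

We fix the following notation. The random graph $H$ has vertex set $\{1,\dots,2m+1\}$, and each pair of vertices of opposite parity is an edge with probability $1/2$, independently. The root is $r=2m+1$. Let $X$ and $Y$ be the sets of even and odd vertices of $H-r$, so that $|X|=|Y|=m$. The adjacency matrix of $H-r$ is
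\[
A=\begin{pmatrix}0&M\\ M^T&0\end{pmatrix},
\]
where $M\in\{0,1\}^{X\times Y}$ is uniformly random. Let $u\in\{0,1\}^X$ be the indicator vector of the neighbourhood of $r$; we also view it as a vector of length $2m$. The integer $\ell\ge15$ is fixed, $m$ is always assumed to be large, and \emph{whp} means with probability tending to $1$ as $m\to\infty$.

Like Koval and Kwan~\cite{KK24}, we first \emph{localise}, showing that any cospectral graph has the same general shape as ours, and then \emph{decode} within graphs of that shape.

\subsection{Hearing the lollipop}
The localisation step is the following.

\begin{lemma}\label{lem:localise}
Whp, every graph cospectral with $L_\ell(H,r)$ is isomorphic to $L_\ell(H',r')$ for some bipartite graph $H'$ with a root $r'$.
\end{lemma}

Counting closed walks is a standard way to recognise graphs such as lollipops (see for example \cite{BJ08}). What makes it work in a dense graph is that short closed walks of \emph{odd} length never enter $H$. These walk counts force every vertex near a short odd cycle to have bounded degree. On the other hand, the largest eigenvalue is so close to the average degree of $H$ that a cospectral graph has room for at most $\ell+4$ vertices of bounded degree. We combine these observations in Section~\ref{sec:localise}, where we also prove the next lemma.

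\begin{lemma}\label{lem:separate}
Let $(H_1,r_1)$ and $(H_2,r_2)$ be rooted bipartite graphs. If $L_\ell(H_1,r_1)$ and $L_\ell(H_2,r_2)$ are cospectral, then $\chi_{H_1}=\chi_{H_2}$ and $\chi_{H_1-r_1}=\chi_{H_2-r_2}$.
\end{lemma}

\subsection{Decoding a rooted bipartite graph}
Most of the paper is devoted to the following theorem.

\begin{theorem}\label{thm:rooted}
Whp, every rooted bipartite graph $(H',r')$ with $\chi_{H'}=\chi_H$ and $\chi_{H'-r'}=\chi_{H-r}$ is isomorphic to $(H,r)$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:random}, given the above]
Theorem~\ref{thm:random} is immediate from Lemmas~\ref{lem:localise} and~\ref{lem:separate} and Theorem~\ref{thm:rooted}.

For Theorem~\ref{thm:main}, write $n=2m+\ell+3$ with $\ell\in\{15,16\}$. Among the $2^{m(m+1)}$ outcomes for $H$, a $(1-o(1))$-fraction are connected and make $L_\ell(H,r)$ DS. For such $H$, the isomorphism class of $L_\ell(H,r)$ determines the rooted graph $(H,r)$ together with its bipartition, so each class arises from at most $(m!)^2$ outcomes. Now $(m!)^2\le(2m+1)!/4^m\le n!/4^m$, and $m(m+3)\ge(n-19)(n-13)/4\ge n^2/4-8n+1$. The bound follows.
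\end{proof}

The proof of Theorem~\ref{thm:rooted} begins with an observation of Wang and Xu~\cite{WX06} (see \cite{God12,Far19} for the rooted setting): the two spectra yield a \emph{rational} orthogonal matrix $Q$ which conjugates the adjacency matrix of $H'-r'$ to $A$. We must show that $Q$ is integral. Reduced modulo $1$, the columns of $Q$ generate a group of the following kind. Write $\T=\R/\Z$.

\begin{definition}\label{def:obstruction}
An \emph{obstruction} is a finite subgroup $\Theta=\Theta_1\oplus\Theta_2$ of $\T^X\oplus\T^Y$ such that:
\begin{enumerate}
\item $M^T\Theta_1\subseteq\Theta_2$ and $M\Theta_2\subseteq\Theta_1$;
\item $u\cdot\theta=0$ for all $\theta\in\Theta_1$;
\item $\Theta_1$ and $\Theta_2$ are the reductions modulo $1$ of subgroups of $\Q^X$ and $\Q^Y$ on which the dot product takes integer values.
\end{enumerate}
\end{definition}

We treat three ranges of sizes. Small nontrivial obstructions may exist, but whp they contain no short nonzero vector, whereas the columns of $Q$ have length $1$ (Section~\ref{sec:eigenvectors}). Whp no obstruction involves a large finite field (Section~\ref{sec:large}). Any remaining obstruction contains one of intermediate size, and these are ruled out by a first moment calculation (Section~\ref{sec:medium}). The three ranges are put together in Section~\ref{sec:decode}.

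\begin{remark}
Theorem~\ref{thm:rooted} is a bipartite, rooted counterpart of Xiang's theorem~\cite{Xia26}. It does not follow from that theorem, and we use no result of \cite{Xia26}, but several ideas are shared. In particular, Xiang treats large primes by listing the prime factors of a discriminant and deleting vertices, building on Nguyen and Wood~\cite{NW22}, and Section~\ref{sec:large} uses the same mechanism. The role of isotropic invariant subspaces comes from the work of Wang and his coauthors~\cite{WX06,Wan17}, and the probabilistic study of the associated $\Z[x]$-modules from Van Werde and Lvov (see \cite{LVW26}). The calculation in Section~\ref{sec:medium} is in the style of Wood's moment method~\cite{Woo17}. Section~\ref{sec:eigenvectors} is inspired by the inverse Littlewood--Offord theory of Tao and Vu~\cite{TV09} and its container form due to Campos, Mattos, Morris and Morrison~\cite{CMMM21}.
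\end{remark}

\section{Preliminaries}

\subsection{Basic observations}
We first record what happens when a vertex is added to a graph.

\begin{fact}\label{fact:border}
Let $P$ be a symmetric matrix over a field, let $y$ be a vector, and let $\tilde P=\left(\begin{smallmatrix}P&y\\ y^T&0\end{smallmatrix}\right)$.
\begin{enumerate}
\item $\det(xI-\tilde P)=\det(xI-P)\bigl(x-\sum_{k\ge0}(y^TP^ky)x^{-k-1}\bigr)$.
\item If $y$ is not orthogonal to $\ker(P-\lambda I)$, then $\dim\ker(\tilde P-\lambda I)=\dim\ker(P-\lambda I)-1$.
\end{enumerate}
\end{fact}
\begin{proof}
Part (1) is the Schur complement formula. For (2), if $(v,t)\in\ker(\tilde P-\lambda I)$ then $(P-\lambda I)v=-ty$. Pairing with a vector in $\ker(P-\lambda I)$ that is not orthogonal to $y$ gives $t=0$. So $\ker(\tilde P-\lambda I)$ consists of the vectors $(v,0)$ with $v\in\ker(P-\lambda I)$ and $v\cdot y=0$.
\end{proof}

\begin{fact}\label{fact:odd}
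If $C$ is a shortest odd cycle in a triangle-free $n$-vertex graph, then at most $2n$ edges meet $C$.
\end{fact}
\begin{proof}
It suffices to show that each vertex has at most two neighbours on $C$. For vertices of $C$ this holds because $C$ has no chord. If a vertex outside $C$ had three neighbours on $C$, these would cut $C$ into three arcs, each of length at least $2$. One arc has odd length, and it would give a shorter odd cycle.
\end{proof}

\subsection{A spectral inequality}
The following is known as Temple's inequality.

\begin{lemma}\label{lem:temple}
Let $P$ be a real symmetric matrix with eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$. Let $f$ be a unit vector and $d=f^TPf$. If $d>\lambda_2$, then $\lambda_1\le d+\|Pf-df\|^2/(d-\lambda_2)$.
\end{lemma}
\begin{proof}
The matrix $(P-\lambda_1I)(P-\lambda_2I)$ is positive semidefinite, and its quadratic form at $f$ equals $\|Pf-df\|^2+(d-\lambda_1)(d-\lambda_2)$.
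\end{proof}

\subsection{Vectors with entries in an abelian group}
For $t\in\T$, let $\|t\|$ be its distance from $0$. For a vector over $\T$, let $\|\theta\|^2=\sum_i\|\theta_i\|^2$; this satisfies the triangle inequality. We will use the inequality
\begin{equation}\label{eq:cos}
\bigl|\tfrac12(1+e^{2\pi it})\bigr|=|\cos\pi t|\le1-4\|t\|^2\le e^{-4\|t\|^2}.
\end{equation}
A \emph{character} of an abelian group $U$ is a homomorphism $U\to\T$, and $\widehat U$ is the group of characters. Consider a vector $z\in U^J$, for a finite index set $J$. Homomorphisms are applied to $z$ entrywise, and $z_S$ is the restriction of $z$ to $S\subseteq J$. For $c\in\Z^J$ we write $c\cdot z=\sum_ic_iz_i$, and we call this a \emph{signed sum} if $c\in\{-1,0,1\}^J$.

\begin{definition}
Let $\rho(z)=\max_{g\in U}\Pr[\xi\cdot z=g]$, where $\xi\in\{0,1\}^J$ is uniformly random. For finite $U$, say that $z$ is \emph{spread} if $\|\theta(z)\|^2\ge|J|/40$ for every nonzero $\theta\in\widehat U$.
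\end{definition}

Note that $\rho(z_S)\ge\rho(z)\ge1/|U|$.

\begin{fact}\label{fact:dissociated}
There is $S\subseteq J$ with $|S|\le\log_2(1/\rho(z))$ such that every entry of $z$ is a signed sum of $z_S$.
\end{fact}
\begin{proof}
Take a maximal $S$ for which the subset sums of $z_S$ are distinct. Then $\rho(z)\le\rho(z_S)=2^{-|S|}$.
\end{proof}

\subsection{Counting with finite abelian groups}
For finite abelian groups we have $|\Hom(U,V)|=|U\otimes V|\le|V|^{\log_2|U|}$. It is well known that the number of abelian groups of order $d$, and the number of divisors of $d$, are both $d^{o(1)}$ as $d\to\infty$.

\begin{lemma}\label{lem:groups}
Let $U,V$ be finite abelian groups.
\begin{enumerate}
\item $\dfrac{|U\otimes V|^2}{|U\otimes U||V\otimes V|}\le\dfrac{\gcd(|U|,|V|)}{\lcm(|U|,|V|)}$.
\item The ratio $\kappa(U)=|U\otimes U|/|\Aut U|$ is at most $|U|^{o(1)}$ as $|U|\to\infty$.
\end{enumerate}
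\end{lemma}
\begin{proof}
For (1) we may assume that $U,V$ are $p$-groups. Let $a_t$ and $b_t$ be their numbers of cyclic factors of order at least $p^t$. Then $|U\otimes V|=p^{\sum a_tb_t}$, so the left-hand side is $p^{-\sum(a_t-b_t)^2}\le p^{-|\sum a_t-\sum b_t|}$, as required.

For (2), let $k_{p,t}$ be the multiplicity of $\Z/p^t\Z$ in the primary decomposition of $U$. The formula for the number of automorphisms \cite[II.(1.6)]{Mac95} says that $1/\kappa(U)=\prod_{p,t}\prod_{i=1}^{k_{p,t}}(1-p^{-i})$. Each inner product exceeds $1/4$. If $k$ of them are nonempty then $k!\le|U|$, so $\kappa(U)\le4^k\le|U|^{o(1)}$.
\end{proof}

\section{Localising to graphs with a lollipop}\label{sec:localise}

In this section we prove Lemmas~\ref{lem:localise} and~\ref{lem:separate}. Let $G=L_\ell(H,r)$ and $N=2m+1$, so $G$ has $n=N+\ell+2$ vertices. Let $e$ be its number of edges and let $\lambda_1\ge\lambda_2\ge\cdots$ be its eigenvalues. The randomness of $H$ is used only in the next lemma.

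\begin{lemma}\label{lem:perron}
Whp $G$ is connected, $e=(1/8+o(1))N^2$, and $\lambda_1\le2e/N+1/2+o(1)$.
\end{lemma}
\begin{proof}
The first two assertions are standard. For the third, apply Lemma~\ref{lem:temple} to the adjacency matrix $P$ of $G$, with $f$ the normalised indicator vector of $V(H)$. Then $d$ is the average degree of $H$, so $d=2e/N+o(1)=(1/4+o(1))N$. The degrees within each part of $H$ are independent binomial random variables, so by Chebyshev's inequality, whp
\[
\|Pf-df\|^2\le\frac1N\Bigl(1+\sum_{v\in V(H)}(\deg_H(v)-m/2)^2\Bigr)=(1/8+o(1))N.
\]
Finally, $\E P$ is within $O(1)$, in operator norm, of a matrix with only one positive eigenvalue. Whp $\|P-\E P\|=O(\sqrt N)$, by the standard bound for matrices with independent bounded entries \cite[Theorem~4.4.5]{Ver18}. So $\lambda_2=O(\sqrt N)$, and the result follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:localise}]
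Assume the conclusions of Lemma~\ref{lem:perron}, and let $G'$ be cospectral with $G$. Then $G'$ has $n$ vertices and $e$ edges, and the same number of closed walks of each length as $G$.

\begin{claim}\label{claim:room}
Let $W\subseteq V(G')$. If $W$ meets $o(N)$ edges, then $|W|\le\ell+4$. If $W$ meets at most $(2+o(1))N$ edges, then $|W|\le\ell+20$.
\end{claim}
\begin{proof}
Suppose that $W$ meets $tN$ edges, with $t=O(1)$, and that $|W|=\ell+2+k$ with $k\ge0$. The average degree of $G'-W$ is at most $\lambda_1$, so
\[
\frac{2e}N+\frac12+o(1)\ge\frac{2(e-tN)}{N-k}\ge\Bigl(\frac{2e}N-2t\Bigr)\Bigl(1+\frac kN\Bigr)=\frac{2e}N-2t+\Bigl(\frac14+o(1)\Bigr)k.
\]
Hence $k\le2+8t+o(1)$.
\end{proof}

Since $G-ab$ is bipartite, every closed walk of odd length in $G$ uses the edge $ab$. If it also uses an edge of $H$, its length is at least $2\ell+5$. Therefore:
\begin{itemize}
\item[$(\ast)$] for odd $k\le2\ell+3$, the graph $G'$ has exactly as many closed walks of length $k$ as the lollipop does.
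\end{itemize}
In particular $G'$ has exactly one triangle. Call a vertex of $G'$ \emph{light} if it lies on a closed walk of odd length at most $2\ell+1$. Such a walk can be lengthened by stepping to any neighbour of the vertex and back, so by $(\ast)$ light vertices have degree $O(1)$. By Claim~\ref{claim:room}, there are at most $\ell+4$ light vertices.

Let $K$ be a component of $G'$ which has $\lambda_1$ as an eigenvalue. It has more than $\lambda_1$ vertices, so not all of them are light. Since $G$ is connected and not bipartite, $-\lambda_1$ is not an eigenvalue, so $K$ is not bipartite.

\begin{claim}
The triangle of $G'$ lies in $K$.
\end{claim}
\begin{proof}
Suppose not, and let $C$ be a shortest odd cycle in $K$, of length $2j+1\ge5$. If $j>\ell$, then $C$ and the triangle together have at least $2\ell+6>\ell+20$ vertices. By Fact~\ref{fact:odd} they meet at most $2n+O(1)$ edges, contradicting Claim~\ref{claim:room}.

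If $j\le\ell$, then every vertex within distance $\ell-j$ of $C$ is light. These vertices do not exhaust $K$, so there are at least $2j+1+(\ell-j)\ge\ell+3$ of them. With the triangle we get $\ell+6$ light vertices, which is again a contradiction.
\end{proof}

All vertices within distance $\ell-1$ of the triangle are light, so $K$ has a vertex $r'$ at distance exactly $\ell$ from the triangle. A shortest path to $r'$, together with the triangle, is a copy of the lollipop in $G'$. By $(\ast)$, every closed walk in $G'$ of odd length at most $2\ell+3$ is a walk in this copy.

Any edge at a vertex of the copy other than $r'$ lies on such a walk, and so belongs to the copy. This means that $G'\cong L_\ell(H',r')$ for some graph $H'$. Moreover, $H'$ has no odd cycle of length at most $2\ell+3$. If it had any odd cycle, then a shortest one would have at least $2\ell+5>\ell+20$ vertices and would meet at most $2N+1$ edges of $G'$, contradicting Claim~\ref{claim:room}. So $H'$ is bipartite.
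\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:separate}]
Let $G_1=L_\ell(H_1,r_1)$. For $0\le i\le\ell+1$, let $p_i$ be the characteristic polynomial of $G_1-\{a,b,v_0,\dots,v_{i-1}\}$, so $p_\ell=\chi_{H_1}$ and $p_{\ell+1}=\chi_{H_1-r_1}$. Taking the Schur complement of the block indexed by $a,b$ gives
\[
\frac{\chi_{G_1}}{x+1}=(xp_0-2p_1)-p_0.
\]
Each $p_i$ is the characteristic polynomial of a bipartite graph, so it is an even or odd polynomial according to the parity of its degree. Thus $xp_0-2p_1$ and $p_0$ have opposite parities, and both can be read off from $\chi_{G_1}$. This determines $p_0$ and $p_1$. Expanding at the leaf $v_i$ gives $p_{i+2}=xp_{i+1}-p_i$ for $0\le i<\ell$, which determines the other $p_i$. The same procedure applies to $(H_2,r_2)$.
\end{proof}

\section{Eigenvectors with entries in an abelian group}\label{sec:eigenvectors}

In this section we show that the eigenvectors of $MM^T$ have no additive structure, over all abelian groups simultaneously. We need this for submatrices too, so in this section only, $X$ and $Y$ are arbitrary sets with $m/5\le|X|,|Y|\le m$ whose sizes differ by at most $1$, and $M\in\{0,1\}^{X\times Y}$ is uniformly random.

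\begin{proposition}\label{prop:typical}
With probability $1-e^{-\Omega(m)}$, the following holds. Let $U$ be any abelian group, let $\phi$ be an endomorphism of $U$, and let $z\in U^X$ be a vector whose entries generate $U$ and which satisfies $MM^Tz=\phi(z)$.
\begin{enumerate}
\item If $|U|>2m^{10}$ (possibly $|U|=\infty$), then $\rho(z)\le m^{-10}$.
\item If $|U|\le m^{30}$, then $z$ is spread.
\end{enumerate}
\end{proposition}

We call a bipartite graph \emph{typical} if its biadjacency matrix and the transpose of this matrix both have the property in Proposition~\ref{prop:typical}.

\subsection{Containers}
Let $\delta=m^{-1/10}$. For $z\in U^J$ and $S\subseteq J$, let $\mu_S$ be the distribution of $\xi\cdot z_S$, viewed as an element of $\ell^2(U)$, and let $f_S=\|\mu_S\|_2^2$. Let $\tau_g$ denote translation by $g$. For disjoint $S',S''\subseteq J$, define
\[
B(z;S',S'')=\bigl\{g\in U:\ \|\mu_S-\tau_g\mu_S\|_2^2\le4\delta f_S\text{ for both }S\in\{S',S''\}\bigr\}.
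\]

\begin{lemma}\label{lem:container}
Suppose that $\rho(z)\ge\exp(-\log^3m)$. Then there are disjoint $S',S''\subseteq J$ such that $S=S'\cup S''$ and $B=B(z;S',S'')$ have the following properties.
\begin{enumerate}
\item $|S|\le m^{1/5}$, every element of $B$ is a signed sum of $z_S$, and $z_i\in B$ for all $i\notin S$.
\item $|B|\rho(z_S)\le1+9\delta$.
\item If the entries of $z$ generate $U$, then $|B|\rho(z_S)\le0.9$ or $|U|\rho(z_S)\le1+9\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Starting from $S'=\emptyset$, repeatedly add to $S'$ any index that multiplies $f_{S'}$ by at most $1-\delta$. We always have $\rho(z)^2\le f_{S'}\le1$, so this stops after at most $2\delta^{-1}\log^3m$ steps. Construct $S''$ in the same way inside $J\setminus S'$. Write $\mu',\mu'',f',f''$ for the corresponding distributions and squared norms. By the parallelogram law,
\[
f_{S'\cup\{i\}}=f'-\tfrac14\|\mu'-\tau_{z_i}\mu'\|_2^2\qquad(i\notin S'),
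\]
and likewise for $S''$. So $z_i\in B$ for all $i\notin S$.

The set $B$ is symmetric and contains $0$. For $g\in B+B$, the triangle inequality gives $\|\mu'-\tau_g\mu'\|_2^2\le16\delta f'$, that is,
\begin{equation}\label{eq:period}
\langle\mu',\tau_g\mu'\rangle\ge(1-8\delta)f'.
\end{equation}
In particular $g$ is a difference of two subset sums of $z_{S'}$, which completes the proof of (1).

Since $\sum_g\langle\mu',\tau_g\mu'\rangle=1$, we get $|B+B|f'\le1+9\delta$, and similarly for $f''$. As $\mu_S=\mu'*\mu''$, the Cauchy--Schwarz inequality gives $\rho(z_S)\le\sqrt{f'f''}$. Hence $|B+B|\rho(z_S)\le1+9\delta$, which implies (2).

For (3), suppose that $|B|\rho(z_S)>0.9$. Then $K=B+B=B-B$ has $|K|<\frac32|B|$. By a standard argument, $K$ is a subgroup. (For $g\in K$ we have $|B\cap(B+g)|\ge2|B|-|K|>|B|/2$. So any two of these sets intersect, and therefore $K-K\subseteq K$.) If $K=U$ we are done. Otherwise $z_i\notin K$ for some $i$, and necessarily $i\in S$; say $i\in S'$. Then $\mu'$ gives mass at most $1/2$ to each coset of $K$, so $\sum_{g\in K}\langle\mu',\tau_g\mu'\rangle\le1/2$. By \eqref{eq:period}, $|K|f'\le(1+9\delta)/2$. But then $|K|\rho(z_S)\le(1+9\delta)/\sqrt2<0.9$, a contradiction.
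\end{proof}

\subsection{The union bound}

\begin{proof}[Proof of Proposition~\ref{prop:typical}]
Suppose that $(U,\phi,z)$ violates (1) or (2). Then $\rho(z)\ge m^{-30}$. Let $w=M^Tz\in U^Y$, so that
\begin{equation}\label{eq:system}
M^Tz=w,\qquad Mw=\phi(z).
\end{equation}
By Fact~\ref{fact:dissociated}, every subset sum of $w$ is an integer combination of the same $O(\log m)$ elements, with coefficients at most $m^2$ in absolute value. So $\rho(w)\ge\exp(-O(\log^2m))$. Apply Lemma~\ref{lem:container} to $z$, obtaining $S=S'\cup S''$ and $B$. Apply it also to $w$, obtaining $T=T'\cup T''$ and a container $C$.

For fixed $U,\phi,z,w,S,T$, we claim that
\begin{equation}\label{eq:prob}
\Pr[\eqref{eq:system}\text{ holds}]\le\rho(z_S)^{|Y|-|T|}\rho(w_T)^{|X|-|S|}\le e^{o(m)}\rho(z_S)^{|X|}\rho(w_T)^{|Y|}.
\end{equation}
Indeed, condition on the entries of $M$ outside $S\times(Y\setminus T)$ and $(X\setminus S)\times T$. The equation for each column $j\notin T$ then depends only on the entries in $S\times\{j\}$, and the equation for each row $i\notin S$ depends only on the entries in $\{i\}\times T$. These sets of entries are disjoint, which gives the first inequality. The second holds because $|S|,|T|\le m^{1/5}$ and $\rho(z_S),\rho(w_T)\ge\exp(-\log^3m)$.

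We now take a union bound, distinguishing the two outcomes of Lemma~\ref{lem:container}(3) for $z$.

\medskip\noindent\textbf{Case 1: $|B|\rho(z_S)\le0.9$.}
There are infinitely many possibilities for $U$, but only a little information about $U$ matters. Consider the list of the $s\le3m^{1/5}$ elements $z_i$, $\phi(z_i)$ (for $i\in S$) and $w_j$ (for $j\in T$). Define the \emph{skeleton} to consist of $S',S'',T',T''$ and the set $\mathcal R\subseteq\Z^s$ of all linear relations among these elements with coefficients at most $2m$ in absolute value.

There are $e^{o(m)}$ skeletons. To see this, note that $\mathcal R$ is determined by the group it generates, and that this group is generated by $O(s\log m)$ elements of $\mathcal R$. Indeed, by Hadamard's inequality, a maximal linearly independent subset of $\mathcal R$ generates a subgroup of index at most $(2m\sqrt s)^s$, and each further generator that is needed at least halves the index. So there are $\exp(O(s^2\log^2m))$ possibilities for $\mathcal R$.

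The skeleton determines $\rho(z_S)$ and $\rho(w_T)$. It also determines which signed sums of $z_S$ and of $w_T$ coincide, and which of them lie in $B$ and $C$. So, given the skeleton, we can describe each entry of $z$ and $w$ as a signed sum of $z_S$ or $w_T$, using one of at most $|B|^{|X|}|C|^{|Y|}$ descriptions in total. Given such a description, each equation in \eqref{eq:system} says that a certain vector in $[-m,m]^s$, depending only on $M$, belongs to $\mathcal R$. Thus \eqref{eq:system} is the same event for all $(U,\phi,z,w)$ with a given skeleton and description, and we may bound its probability by \eqref{eq:prob}. The total probability of this case is at most
\[
e^{o(m)}\,0.9^{|X|}(1+9\delta)^{|Y|}=e^{-\Omega(m)}.
\]

\medskip\noindent\textbf{Case 2: $|U|\rho(z_S)\le1+9\delta$.}
Here (1) cannot be violated, since $\rho(z)\le\rho(z_S)$. So $|U|\le m^{30}$, and $\|\theta(z)\|^2<|X|/40$ for some nonzero $\theta\in\widehat U$. There are $e^{o(m)}$ choices for $U,\phi,\theta,S,T',T''$ and $w_T$, and then at most $|C|^{|Y|}$ choices for $w$.

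For uniformly random $g\in U$ we have $\E\cos(2\pi\theta(g))=0$, so $\E\|\theta(g)\|^2\ge1/(2\pi^2)>1/20$. By Hoeffding's inequality there are at most $e^{-|X|/50}|U|^{|X|}$ choices for $z$. By \eqref{eq:prob}, the total probability of this case is at most $e^{o(m)}e^{-|X|/50}(1+9\delta)^{|X|+|Y|}=e^{-\Omega(m)}$.
\end{proof}

\section{Excluding large fields}\label{sec:large}

We return to the notation of Section~\ref{sec:overview}. A nonzero vector $v$ over a field is \emph{isotropic} if $v\cdot v=0$. Call $\lambda$ \emph{large} if either $\lambda\in\R$, or $\lambda\in\overline\F_p$ for some prime $p$ and $|\F_p(\lambda^2)|>2m^{10}$.

\begin{lemma}\label{lem:large}
Whp the following hold.
\begin{enumerate}
\item The vectors $u,Au,\dots,A^{2m-1}u$ are linearly independent over $\Q$.
\item For every prime $p$, no isotropic eigenvector of $A$ over $\overline\F_p$ with a large eigenvalue is orthogonal to $u$.
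\end{enumerate}
\end{lemma}

Part (1) is a bipartite variant of results of Tao and Vu~\cite{TV17} and O'Rourke and Touri~\cite{OT16}. It comes out of the same argument as (2).

\begin{proof}
We reveal $H$ one vertex at a time. Let $j_0=\lfloor m/2\rfloor$. For $j_0\le j\le2m$, let $H_j$ be the subgraph induced on $\{1,\dots,j\}$, let $A_j$ be its adjacency matrix, and let $u_j\in\{0,1\}^j$ be the indicator vector of the neighbourhood of $j+1$ in it. Thus $A_{2m}=A$ and $u_{2m}=u$. Let $E_j(\lambda)=\ker(A_j-\lambda I)$, over $\R$ or $\overline\F_p$ as appropriate.

Call a vector of length $j$ \emph{exposed} if it is nonzero at some vertex with the same parity as $j$. These vertices are the potential neighbours of $j+1$. Every nonzero $E_j(\lambda)$ contains an exposed vector. Indeed, if $\lambda\ne0$ then each eigenvector is nonzero on both parts of $H_j$. If $\lambda=0$ then the assertion follows from the rank--nullity theorem, because the part containing $j$ is at least as large as the other part.

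\begin{claim}\label{claim:test}
Condition on a typical outcome of $H_j$. If $\lambda$ is large and $v\in E_j(\lambda)$ is exposed, then $\Pr[v\cdot u_j=0]\le m^{-10}$.
\end{claim}
\begin{proof}
Let $z\ne0$ be the restriction of $v$ to the part containing $j$, and let $U$ be the additive group generated by its entries. Writing $M_j$ for the biadjacency matrix with rows in this part, we have $M_jM_j^Tz=\lambda^2z$. So multiplication by $\lambda^2$ is an endomorphism of $U$. As $\lambda$ is large, it follows that $|U|>2m^{10}$. Now apply Proposition~\ref{prop:typical}(1).
\end{proof}

Say that $\lambda\in\overline\F_p$ is \emph{suspicious at step $j$} if it is large and $E_j(\lambda)$ contains an isotropic vector $v$. Then $v\in v^\perp$, and $A_j$ acts as $\lambda$ on both the line spanned by $v$ and the quotient by $v^\perp$. So $\lambda$ is a repeated root of $\chi_{H_j}$, and $p$ divides the discriminant of $\chi_{H_j}$. If $A_j$ has distinct real eigenvalues, this discriminant is a nonzero integer of absolute value at most $(2j)^{j^2}$. In that case there are only $O(m^3\log m)$ suspicious values at step $j$, over all primes together.

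Say that $E_j(\lambda)$ is \emph{rich} if it contains more than two isotropic lines. Over $\overline\F_p$, this happens exactly when its dimension is at least $3$, or its dimension is $2$ and all its nonzero vectors are isotropic.

For each $j$ such that $H_j$ is typical, we choose \emph{test vectors}, depending only on $H_j$, as follows.
\begin{itemize}
\item For each real eigenvalue $\lambda$ of $A_j$, choose an exposed vector in $E_j(\lambda)$.
\item If the real eigenvalues of $A_j$ are distinct, then for each $\lambda$ that is suspicious at step $j$, choose an exposed vector in $E_j(\lambda)$. If $E_j(\lambda)$ is not rich, also choose a vector spanning each of its exposed isotropic lines.
\end{itemize}
There are $O(m^4\log m)$ test vectors in total. By Proposition~\ref{prop:typical} and Claim~\ref{claim:test}, whp every $H_j$ is typical and no test vector at step $j$ is orthogonal to $u_j$. Assume from now on that this is so.

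\medskip\noindent\textbf{Characteristic zero.}
Suppose that $\lambda\in\R$ and $\dim E_{j+1}(\lambda)\ge2$. Then some eigenvector vanishes at $j+1$, so $E_j(\lambda)\ne0$ and this space contains a test vector. By Fact~\ref{fact:border}(2), $\dim E_j(\lambda)=\dim E_{j+1}(\lambda)+1$. Iterating, we see that if $\dim E_j(\lambda)\ge2$ for some $j\in[m,2m]$, then $\dim E_{j_0}(\lambda)\ge m-j_0+2>j_0$, which is absurd.

So $A_j$ has distinct eigenvalues for all $j\in[m,2m]$. In particular every real eigenvector of $A$ is a multiple of a test vector, and so is not orthogonal to $u$. This proves (1).

\medskip\noindent\textbf{Positive characteristic.}
Suppose that $\lambda\in\overline\F_p$ is large and that $E_{j+1}(\lambda)$ is rich, where $j\ge m$. Then it contains an isotropic vector vanishing at $j+1$, so $\lambda$ is suspicious at step $j$. As before, $\dim E_j(\lambda)=\dim E_{j+1}(\lambda)+1\ge3$, so $E_j(\lambda)$ is rich too. Since $\dim E_m(\lambda)\le m$, iterating shows that neither $E_{2m}(\lambda)$ nor $E_{2m-1}(\lambda)$ is rich.

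Now suppose that $v\in E_{2m}(\lambda)$ is isotropic and orthogonal to $u$. If $v$ is exposed, it is a multiple of a test vector at step $2m$, a contradiction. Otherwise $v$ is supported on odd vertices. Deleting its last entry then gives an exposed isotropic vector in $E_{2m-1}(\lambda)$ which is orthogonal to $u_{2m-1}$, and this is again a contradiction. This proves (2).
\end{proof}

\section{Counting obstructions of intermediate size}\label{sec:medium}

In this section we prove the following lemma.

\begin{lemma}\label{lem:medium}
Whp there is no obstruction $\Theta$ with $m<|\Theta|\le m^{30}$.
\end{lemma}

\subsection{Obstructions as pairs of vectors}
Given an obstruction $\Theta$, let $U=\widehat{\Theta_1}$ and $V=\widehat{\Theta_2}$. Let $z_i\in U$ and $w_j\in V$ be the coordinate functions on $\Theta_1$ and $\Theta_2$. These generate $U$ and $V$, and we can recover $\Theta$ from them: $\Theta_1=\{\theta(z):\theta\in\widehat U\}$, and similarly for $\Theta_2$. Dualising conditions (1) and (2) of Definition~\ref{def:obstruction}, we obtain homomorphisms $\alpha:U\to V$ and $\beta:V\to U$ such that
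\begin{equation}\label{eq:dual}
Mw=\alpha(z),\qquad M^Tz=\beta(w),\qquad u\cdot z=0.
\end{equation}
In particular $MM^Tz=\beta\alpha(z)$ and $M^TMw=\alpha\beta(w)$, so Proposition~\ref{prop:typical}(2) gives the following.

\begin{fact}\label{fact:spread}
If $H-r$ is typical and $\Theta$ is an obstruction with $|\Theta|\le m^{30}$, then $z$ and $w$ are spread. That is, $\|\theta\|^2\ge m/40$ for all nonzero $\theta\in\Theta_1\cup\Theta_2$.
\end{fact}

Say that $z$ is \emph{null} if $\sum_iz_i\otimes z_i=0$ in $U\otimes U$. Condition (3) of Definition~\ref{def:obstruction} implies that $z$ and $w$ are null. Indeed, write $\Theta_1$ as a direct sum of cyclic groups of orders $d_k$, and lift their generators to vectors $\theta_k\in\Q^X$ with integer dot products. Then $U\cong\bigoplus_k\Z/d_k\Z$, with $z_i$ corresponding to $(d_k\theta_{k,i})_k$. The $(k,l)$-component of $\sum_iz_i\otimes z_i$ is $d_kd_l(\theta_k\cdot\theta_l)$, which vanishes in $\Z/\gcd(d_k,d_l)\Z$.

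\subsection{Two Fourier estimates}
In the next two lemmas $U$ and $V$ are abelian groups of order at most $m^{30}$, and the error terms are uniform over such groups.

\begin{lemma}\label{lem:null}
The number of null vectors in $U^X$ is at most $(1+o(1))|U|^m/\sqrt{|U||U\otimes U|}$.
\end{lemma}
\begin{proof}
Let $\Sigma\le U\otimes U$ be generated by the elements $g\otimes g$. If $U=\bigoplus_k\Z/d_k\Z$, then $|\Sigma|=\prod_{k\le l}\gcd(d_k,d_l)=\sqrt{|U||U\otimes U|}$, which is at most $\exp(O(\log^2m))$.

For a nonzero character $\psi$ of $\Sigma$, the function $q(g)=\psi(g\otimes g)$ is not identically zero, and $b(g,h)=q(g+h)-q(g)-q(h)$ is additive in each variable. Let $g,h\in U$ be uniformly random. If $b=0$, then $q$ is a nonzero character and $\E e^{2\pi iq(g)}=0$. Otherwise
\[
\bigl|\E e^{2\pi iq(g)}\bigr|^2\le\E_h\bigl|\E_ge^{2\pi ib(g,h)}\bigr|=\Pr[b(\cdot,h)=0]\le1/2.
\]
By Fourier inversion on $\Sigma$, a uniformly random $z\in U^X$ is null with probability at most $1/|\Sigma|+2^{-m/2}$.
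\end{proof}

\begin{lemma}\label{lem:equi}
Fix spread vectors $z\in U^X$ and $w\in V^Y$, and homomorphisms $\alpha:U\to V$ and $\beta:V\to U$. Then \eqref{eq:dual} holds with probability at most
\[
(1+o(1))\frac{|U\otimes V|}{|U|^{m+1}|V|^m}.
\]
\end{lemma}
\begin{proof}
The vector $u$ is independent of $M$. By Fourier inversion and \eqref{eq:cos}, $\Pr[u\cdot z=0]\le1/|U|+e^{-m/10}=(1+o(1))/|U|$. In the same way, the probability of the two equations involving $M$ is at most
\begin{equation}\label{eq:fourier}
\frac1{|U|^m|V|^m}\sum_{\sigma\in\widehat V^X}\sum_{\tau\in\widehat U^Y}\exp\Bigl(-4\sum_{i,j}\|D_{ij}\|^2\Bigr),\qquad\text{where }D_{ij}=\sigma_i(w_j)+\tau_j(z_i).
\end{equation}
We must show that the double sum is at most $|U\otimes V|+o(1)$. Call a row or column of $D\in\T^{X\times Y}$ \emph{heavy} if its norm exceeds $m^{1/3}$.

\begin{claim}\label{claim:relation}
Suppose that $c\in\Z^X$ vanishes on all heavy rows and has $\|c\|_1\le\log^2m$. If $c\cdot z=0$, then $c\cdot\sigma=0$.
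\end{claim}
\begin{proof}
The combination of the rows of $D$ with coefficients $c$ equals $(c\cdot\sigma)(w)$. Its norm is at most $m^{1/3}\log^2m<\sqrt{m/40}$, and $w$ is spread.
\end{proof}

Of course, the corresponding statement holds for columns.

\medskip\noindent\textbf{Terms with $h\ge1$ heavy rows and columns in total.}
Each such term is at most $\exp(-2hm^{2/3})$. There are at most $(2m)^h$ choices for the heavy rows and columns. Given this choice, apply Fact~\ref{fact:dissociated} to the entries of $z$ in the other rows. We obtain $O(\log m)$ non-heavy rows such that, by Claim~\ref{claim:relation}, the values of $\sigma$ on them determine $\sigma$ on all non-heavy rows. The same applies to $\tau$. So there are at most $\exp(O(h\log m+\log^2m))$ such terms, and their sum over all $h\ge1$ is $o(1)$.

\medskip\noindent\textbf{Terms with no heavy row or column.}
We first show that the group of relations $\{c\in\Z^X:c\cdot z=0\}$ is generated by vectors with $\|c\|_1=O(\log m)$. Consider the random walk on $U$ which at each step picks a uniformly random $i\in X$ and adds $z_i$ with probability $1/2$. Since $z$ is spread, \eqref{eq:cos} shows that the nontrivial Fourier coefficients of one step have modulus at most $9/10$. So after some number $k=O(\log m)$ of steps, every element of $U$ has positive probability. We can therefore write each $g\in U$ as $c_g\cdot z$ with $\|c_g\|_1\le k$, taking $c_0=0$. Let $e_i$ be the $i$th standard basis vector. Modulo the relations $c_g+e_i-c_{g+z_i}$, every $c\in\Z^X$ is congruent to $c_{c\cdot z}$. So these relations generate all the others.

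By Claim~\ref{claim:relation}, $\sigma$ satisfies every relation that $z$ does. Hence $\sigma=\psi(z)$ for some $\psi\in\Hom(U,\widehat V)$. The $j$th column of $D$ is then $\theta_j(z)$, where $\theta_j\in\widehat U$ is given by $\theta_j(g)=\psi(g)(w_j)+\tau_j(g)$. This column is not heavy and $z$ is spread, so $\theta_j=0$. Thus $\psi$ determines $\tau$ as well as $\sigma$. There are therefore at most $|\Hom(U,\widehat V)|=|U\otimes V|$ such terms, each at most $1$.
\end{proof}

\subsection{The first moment}

\begin{proof}[Proof of Lemma~\ref{lem:medium}]
By Proposition~\ref{prop:typical} and Fact~\ref{fact:spread}, it suffices to consider obstructions for which $z$ and $w$ are spread. Fix abelian groups $U,V$ with $m<|U||V|\le m^{30}$. Each such obstruction with $\widehat{\Theta_1}\cong U$ and $\widehat{\Theta_2}\cong V$ gives rise to $|\Aut U||\Aut V|$ pairs $(z,w)$ of null spread vectors satisfying \eqref{eq:dual} for some $\alpha,\beta$. Different obstructions give different pairs. There are $|U\otimes V|^2$ choices for $(\alpha,\beta)$. So by Lemmas~\ref{lem:null} and~\ref{lem:equi}, the expected number of these obstructions is at most
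\begin{equation}\label{eq:moment}
(1+o(1))\,\kappa(U)\kappa(V)\left(\frac{|U\otimes V|^2}{|U\otimes U||V\otimes V|}\right)^{3/2}\frac1{|U|^{3/2}|V|^{1/2}}.
\end{equation}
Write $|U|=gs$ and $|V|=gt$ with $s,t$ coprime, and let $R=gst=\lcm(|U|,|V|)$, so that $R>\sqrt m$. By Lemma~\ref{lem:groups}, the quantity \eqref{eq:moment} is at most
\[
R^{o(1)}(st)^{-3/2}(gs)^{-3/2}(gt)^{-1/2}=R^{o(1)}g^{-2}s^{-3}t^{-2}\le R^{-2+o(1)}.
\]
Each value of $R$ arises from at most $R^{o(1)}$ pairs $(U,V)$. So the total expectation is at most $\sum_{R>\sqrt m}R^{-2+o(1)}=o(1)$.
\end{proof}

\section{Decoding the rooted graph}\label{sec:decode}

\begin{proof}[Proof of Theorem~\ref{thm:rooted}]
Assume that $H-r$ is typical and that the conclusions of Lemmas~\ref{lem:large} and~\ref{lem:medium} hold. This is the case whp. Let $(H',r')$ be as in the theorem. Let $A'$ be the adjacency matrix of $H'-r'$, and let $u'$ be the indicator vector of the neighbourhood of $r'$. Choose a bipartition $X'\cup Y'$ of $H'-r'$ such that $u'$ is supported on $X'$.

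\medskip\noindent\textbf{Step 1: a rational orthogonal matrix.}
By Fact~\ref{fact:border}(1), we have $u^TA^ku=(u')^T(A')^ku'$ for all $k\ge0$. So the square matrices
\[
W=(u,Au,\dots,A^{2m-1}u),\qquad W'=(u',A'u',\dots,(A')^{2m-1}u')
\]
satisfy $W^TW=(W')^TW'$. By Lemma~\ref{lem:large}(1) they are invertible, and $Q=W(W')^{-1}$ is a rational orthogonal matrix. It maps $(A')^ku'$ to $A^ku$ for all $k<2m$, and hence also for $k=2m$ by the Cayley--Hamilton theorem. So
\[
Qu'=u,\qquad QA'=AQ.
\]
The vectors $(A')^ku'$ with $k$ even are supported on $X'$, and those with $k$ odd are supported on $Y'$. Together they span the whole space, so they span $\Q^{X'}$ and $\Q^{Y'}$ respectively. It follows that each column of $Q$ is supported on $X$ or on $Y$.

The lattice $Q\Z^{2m}$ therefore splits as a direct sum of lattices in $\Q^X$ and $\Q^Y$. It is $A$-invariant, it contains $u$, and the dot product takes integer values on it. So its reduction modulo $1$ is an obstruction $\Theta=\Theta_1\oplus\Theta_2$. Note that every $A$-invariant subgroup of the form $\Theta'=\Theta_1'\oplus\Theta_2'$, with $\Theta'_i\le\Theta_i$, is also an obstruction.

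\medskip\noindent\textbf{Step 2: the composition factors are small.}
View $\Theta$ as a finite module over $\Z[y]$, with $y$ acting as $A^2$. Consider a composition factor $\Z[y]/\mathfrak p$, where $\mathfrak p$ is a maximal ideal containing a prime $p$. We claim that $|\Z[y]/\mathfrak p|\le2m^{10}$.

As $\Theta$ is finite, the subgroup annihilated by $\mathfrak p$ is nonzero. Multiplying lifts of its elements by $p$ identifies it with an $A$-invariant subspace of $\F_p^{2m}$. By conditions (2) and (3) of Definition~\ref{def:obstruction}, this subspace is orthogonal to $u$ and to itself. Its span over $\overline\F_p$ therefore contains an isotropic eigenvector of $A$ that is orthogonal to $u$, and the eigenvalue $\lambda$ satisfies $\F_p(\lambda^2)\cong\Z[y]/\mathfrak p$. The claim now follows from Lemma~\ref{lem:large}(2).

\medskip\noindent\textbf{Step 3: the obstruction is small.}
Let $\Theta'$ be an obstruction properly contained in $\Theta$. Choose $\theta\in\Theta_1\cup\Theta_2$ whose image in $\Theta/\Theta'$ is nonzero and is annihilated by a maximal ideal of $\Z[y]$. Then
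\[
\Theta'+\Z[A^2]\theta+\Z[A^2]A\theta
\]
is a strictly larger obstruction contained in $\Theta$. By Step~2, its order is at most $4m^{20}|\Theta'|$. Starting from the trivial group and repeating this, we see that if $|\Theta|>m$ then there is an obstruction whose order lies in $(m,4m^{21}]$. This is ruled out by Lemma~\ref{lem:medium}. So $|\Theta|\le m$.

\medskip\noindent\textbf{Step 4: the obstruction is trivial.}
Each column of $Q$ is a unit vector, so it reduces to an element $\theta\in\Theta_1\cup\Theta_2$ with $\|\theta\|\le1$. By Fact~\ref{fact:spread}, $\theta=0$. Hence $Q$ is an integral orthogonal matrix, that is, a signed permutation matrix. We have $A=QA'Q^T$ and $u=Qu'$, and all the entries of $A,A',u,u'$ are nonnegative, so these equations remain true when the signs are removed from $Q$. The resulting permutation, extended by $r'\mapsto r$, is an isomorphism from $(H',r')$ to $(H,r)$.
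\end{proof}

\begin{thebibliography}{99}

\bibitem{BJ08} R.~Boulet and B.~Jouve, \emph{The lollipop graph is determined by its spectrum}, Electron. J. Combin. \textbf{15} (2008).

\bibitem{CMMM21} M.~Campos, L.~Mattos, R.~Morris and N.~Morrison, \emph{On the singularity of random symmetric matrices}, Duke Math. J. \textbf{170} (2021).

\bibitem{CS57} L.~Collatz and U.~Sinogowitz, \emph{Spektren endlicher Grafen}, Abh. Math. Sem. Univ. Hamburg \textbf{21} (1957).

\bibitem{vDH03} E.~R. van Dam and W.~H. Haemers, \emph{Which graphs are determined by their spectrum?}, Linear Algebra Appl. \textbf{373} (2003).

\bibitem{Far19} A.~Farrugia, \emph{The overgraphs of generalized cospectral controllable graphs}, Electron. J. Combin. \textbf{26} (2019).

\bibitem{God12} C.~Godsil, \emph{Controllable subsets in graphs}, Ann. Comb. \textbf{16} (2012).

\bibitem{GM82} C.~D. Godsil and B.~D. McKay, \emph{Constructing cospectral graphs}, Aequationes Math. \textbf{25} (1982).

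\bibitem{GP56} H.~H. G\"unthard and H.~Primas, \emph{Zusammenhang von Graphentheorie und MO-Theorie von Molekeln mit Systemen konjugierter Bindungen}, Helv. Chim. Acta \textbf{39} (1956).

\bibitem{Hae16} W.~H. Haemers, \emph{Are almost all graphs determined by their spectrum?}, Not. S. Afr. Math. Soc. \textbf{47} (2016).

\bibitem{Kac66} M.~Kac, \emph{Can one hear the shape of a drum?}, Amer. Math. Monthly \textbf{73} (1966).

\bibitem{KK24} I.~Koval and M.~Kwan, \emph{Exponentially many graphs are determined by their spectrum}, Q. J. Math. \textbf{75} (2024), 869--899.

\bibitem{LVW26} N.~Lvov and A.~Van Werde, \emph{On the satisfaction frequency of spectral characterization conditions}, arXiv:2603.26932.

\bibitem{Mac95} I.~G. Macdonald, \emph{Symmetric functions and Hall polynomials}, second ed., Oxford University Press, 1995.

\bibitem{NW22} H.~H. Nguyen and M.~M. Wood, \emph{Random integral matrices: universality of surjectivity and the cokernel}, Invent. Math. \textbf{228} (2022).

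\bibitem{OT16} S.~O'Rourke and B.~Touri, \emph{On a conjecture of Godsil concerning controllable random graphs}, SIAM J. Control Optim. \textbf{54} (2016).

\bibitem{Sch73} A.~J. Schwenk, \emph{Almost all trees are cospectral}, New directions in the theory of graphs, Academic Press, 1973, 275--307.

\bibitem{TV09} T.~Tao and V.~Vu, \emph{Inverse Littlewood--Offord theorems and the condition number of random discrete matrices}, Ann. of Math. \textbf{169} (2009).

\bibitem{TV17} T.~Tao and V.~Vu, \emph{Random matrices have simple spectrum}, Combinatorica \textbf{37} (2017).

\bibitem{Ver18} R.~Vershynin, \emph{High-dimensional probability}, Cambridge University Press, 2018.

\bibitem{Wan17} W.~Wang, \emph{A simple arithmetic criterion for graphs being determined by their generalized spectra}, J. Combin. Theory Ser. B \textbf{122} (2017).

\bibitem{WX06} W.~Wang and C.-X. Xu, \emph{A sufficient condition for a family of graphs being determined by their generalized spectra}, European J. Combin. \textbf{27} (2006).

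\bibitem{Woo17} M.~M. Wood, \emph{The distribution of sandpile groups of random graphs}, J. Amer. Math. Soc. \textbf{30} (2017).

\bibitem{Xia26} Z.~Xiang, \emph{Almost all graphs are determined by their generalized spectrum}, arXiv:2610.11047.

\end{thebibliography}
\end{document}
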